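\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\SE}{SE}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\mult}{mult}

\newtheorem{thr}{Theorem}[section]
\newtheorem{lmm}[thr]{Lemma}
\newtheorem{prp}[thr]{Proposition}
\newtheorem{crl}[thr]{Corollary}
\theoremstyle{definition}\newtheorem{dfn}[thr]{Definition}
\theoremstyle{remark}\newtheorem{rmk}[thr]{Remark}

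\title{Algebraic independence of crystalline periods of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound from below the transcendence degree of Andr\'e's $p$-adic periods for motives of K3 type over a number field. At a supersingular place the bound is half the rank. For example, a K3 surface of Picard number one with supersingular reduction at a prime not dividing its degree has eleven algebraically independent crystalline periods.
\end{abstract}
\maketitle

\section{Introduction}

Consider a smooth projective variety $X$ over a number field $K$, with good reduction at a place $v$ above $p$, and write $\overline X$ for the geometric special fibre. Berthelot and Ogus \cite{BO83} constructed an isomorphism
\[
H^*_{\dR}(X/K)\otimes_K\Qb_p\cong H^*_{\mathrm{cris}}(\overline X)\otimes\Qb_p .
\]
The coordinates of the classes of algebraic cycles on $\overline X$ in a $K$-basis of de Rham cohomology are the \emph{crystalline periods} of $X$ at $v$. They go back to Andr\'e \cite{And03}. Ancona and Fr\u{a}\c{t}il\u{a} \cite{AF} gave a Tannakian upper bound for their transcendence degree, and formulated a $p$-adic analogue of Grothendieck's period conjecture which predicts equality. One thus expects many algebraically independent periods whenever many cycles on $\overline X$ fail to lift.

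For complex periods there is the theorem of Chudnovsky \cite{Chu80}, and K3 surfaces were studied in \cite{BC16,KSV}. Much stronger results on complex periods have very recently been announced.\footnote{See \cite{OAI26}. We know this preprint only through its citation in later work such as \cite{Joint26}, and we do not use it.} For crystalline periods of K3 surfaces we know of no published result of algebraic independence. Our goal is to obtain one in which the transcendence degree grows linearly with the number of cycles that do not lift.

\begin{thr}\label{thm:K3}
Let $X/K$ be a K3 surface having a smooth projective model at $v$, with a polarisation of degree prime to $p$. Let $\rho$ and $\overline\rho$ be the Picard numbers of $X_{\Qb}$ and $\overline X$, and put $d=22-\rho$ and $j=\overline\rho-\rho$.
\begin{enumerate}
\item The crystalline periods of the divisors on $\overline X$ generate a field of transcendence degree at least $jd/(j+d)$. For supersingular $\overline X$ this is $d/2$.
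\item The entries of the matrix of the linearised crystalline Frobenius, in a $K$-basis of $H^2_{\dR}(X/K)$, generate a field of transcendence degree at least $j(d-j)/d$.
\end{enumerate}
\end{thr}

Both parts follow from Theorem \ref{thm:main}, which applies to Hodge structures of K3 type of any rank and to any $p$. No hypothesis on endomorphisms is needed. The bound $d/2$ is the best possible in terms of $d$ alone (Remark \ref{rmk:sharp}). We do not prove the full period conjecture, which predicts $d(d-1)/2$ at a supersingular place when the Mumford--Tate group is as large as possible.

The proof begins by adding a large number of algebraic classes to the motive, and taking a finite Galois stable set of Hecke translates of the resulting point on an orthogonal Shimura variety. The cycles which do not lift force these points onto few $p$-adic leaves of the Gauss--Manin connection (\S\ref{sec:red}). A zero estimate over $\C$ shows that the same points impose many independent conditions on algebraic functions (\S\ref{sec:zero}). Comparing the two counts produces polynomials which are very small at the periods.

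Isogenies were used in transcendence proofs in \cite{BDGP96,And96}. Our auxiliary functions are of the kind introduced by Waldschmidt \cite{Wal81}. The zero estimate combines the B\'ezout method of Masser--W\"ustholz and Philippon \cite{Phi86b} with the idea of Shidlovsky's lemma, and it counts points by Lelong numbers, as Bombieri did in \cite{Bom70}.

As a further application, an abelian surface with geometric endomorphism ring $\Z$ and supersingular reduction has three algebraically independent crystalline periods (Corollary \ref{cor:ab}).

\subsection{Notations and conventions}

We fix embeddings $\Qb\subset\C$ and $\Qb\subset\Qb_p\subset\C_p$, and an odd prime $\ell\ne p$. The place induced on a number field by the second embedding is always called $v$, and $|p|_v=1/p$. A bar over a variety with good reduction at $v$ denotes its geometric special fibre. The \emph{house} of an algebraic number is the largest modulus of its complex conjugates.

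We write $N=\ell^e$, where $e$ tends to infinity. Constants implied by $\ll$ and $O(\cdot)$ may depend on all the data chosen before $e$.

\section{Crystalline periods of K3 type}\label{sec:K3type}

A \emph{Hodge structure of K3 type} will be a $\Q$-Hodge structure $M$ of type $\{(1,-1),(0,0),(-1,1)\}$ with $h^{1,-1}=1$. It comes with a symmetric pairing of Hodge structures $\langle\ ,\ \rangle$, positive definite on the real classes of type $(0,0)$ and negative definite on their orthogonal complement. Its Clifford algebra $C(M)$ is defined by $x^2=\langle x,x\rangle$.

\begin{dfn}
A \emph{Kuga--Satake variety} for $M$ is a non-zero complex abelian variety $A$, with a left $C(M)$-module structure on $H_1(A,\Q)$ such that $F^0H_1(A,\C)$ is the kernel of $F^1M_\C$. We call $M$ \emph{admissible} if $A$ is defined over $\Qb$ and has good reduction at $v$.
\end{dfn}

The module $C(M)$ itself gives a Kuga--Satake variety, with a polarisation for which $M$ acts by self-adjoint operators \cite{Del72,MP16}. For admissible $M$, Deligne's theorem on absolute Hodge cycles \cite{Del82} shows that
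\[
M_{\dR}:=M_\C\cap\End H_1^{\dR}(A/\Qb)
\]
is a $\Qb$-structure on $M_\C$. The space $\SE(M)$ of \emph{special endomorphisms} consists of those elements of $\End(\overline A)\otimes\Q$ whose $\ell$-adic realisation lies in $M_\ell=M\otimes\Q_\ell$ and whose crystalline realisation lies in $M_{\dR}\otimes\Qb_p$. It contains the space $M_0$ of Hodge classes of $M$.

\begin{lmm}\label{lem:KS}
Admissibility, $M_{\dR}$ and $\SE(M)$ do not depend on $A$. The pairing is $\Q$-valued and positive definite on $\SE(M)$. In particular $\SE(M)\otimes\Q_\ell$ and $\SE(M)\otimes\Qb_p$ inject into the two realisations.
\end{lmm}

\begin{proof}
Let $H=H_1(A,\Q)$, and let $H^-$ be the same Hodge structure with $x\in M$ acting as $-x$. The algebra $C(M)$ is semisimple and has no proper non-zero graded ideal. Hence $H\oplus H^-$ is faithful, and every finitely generated module is a summand of one of its powers. Now $C(M)$-linear maps are morphisms of Hodge structures, so they come from homomorphisms up to isogeny. These commute with special endomorphisms, as one sees $\ell$-adically. This proves the first claim. For the second, take $H=C(M)$. Then $s\in\SE(M)$ is fixed by a Rosati involution, and $s\circ s=\langle s,s\rangle$.
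\end{proof}

\begin{thr}\label{thm:main}
Let $M$ be admissible of rank $m$. Let $S\subset\SE(M)$ be a subspace of dimension $j$ such that $S\cap M_0=0$ and $S^\perp\cap M_0=0$. Then the field of definition over $\Qb$ of the subspace
\[
S\otimes\Qb_p\subset M_{\dR}\otimes\Qb_p
\]
has transcendence degree at least $j(m-j)/m$.
\end{thr}

\subsection{The period matrix}\label{ssec:matrix}

The proof occupies \S\S\ref{sec:crit}--\ref{sec:poly}. We may assume $0<j<m$, and we put $n=m-j$. Write $M=T\oplus M_0$ with $T=M_0^\perp$, and let $d=\dim T$ and $i=\dim M_0$. The Hodge structure $T$ is simple. Fix a lattice $M_\Z=T_\Z\oplus M_{0,\Z}$ on which the pairing is integral. Fix also a basis $\eta_1,\dots,\eta_m$ of $M_{\dR}$ adapted to the decomposition, with $\eta_1\in F^1$. The coordinates of $\eta_1$ in a basis of $T_\Z$ are linearly independent over $\Q$, because a rational vector orthogonal to $\eta_1$ is a Hodge class.

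An $m\times n$ matrix $\Xi$ has an upper block $\Xi_1$ with $d$ rows and a lower block $\Xi_2$ with $i$ rows. We call $\Xi$ \emph{regular} if $\Xi_1$ has rank $n$ and $\Xi_2$ has rank $i$.

Let $\Theta$ be a matrix whose columns express a basis of $(S\otimes\Qb_p)^\perp$ in terms of the $\eta_a$. We choose its entries to be $v$-integral and to lie in the field of definition considered in Theorem \ref{thm:main}. By Lemma \ref{lem:KS}, the two hypotheses on $S$ say that $\Theta$ is regular.

\section{Algebraic independence \`a la Philippon}\label{sec:crit}

As in \cite{Phi86a}, we obtain algebraic independence from small polynomials without common zeros. The form of this principle that we need is a consequence of the arithmetic Nullstellensatz.

\begin{lmm}\label{lem:crit}
Let $\theta\in\Qb_p^s$ be $v$-integral, generating a field of transcendence degree $t$. Let $k$ be a number field, and $g$ a polynomial over $\Z$ with $g(\theta)\neq0$. There is a constant $C$ with the following property. Let $L\geq2$ and $h\geq L\log L$. Consider polynomials $P_a$ over $\cO_k$, of degree $\le L$ and with coefficients of house $\le\exp(h)$, such that $g$ vanishes at their common complex zeros. Then
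\[
\max_a|P_a(\theta)|_v\geq\exp(-CL^th).
\]
\end{lmm}

\begin{proof}
We may assume the $P_a$ linearly independent over $k$, so there are at most $(L+1)^s$ of them. Express their coefficients in a $\Z$-basis of $\cO_k$, and treat the basis elements as new variables. Let $Y$ be the Zariski closure over $\Q$ of the point formed by $\theta$ and this basis. It has pure dimension $t$. The hypothesis on zeros is invariant under Galois conjugation, so $g$ vanishes at the common zeros of the $P_a$ on $Y$.

For fixed $Y$ and $g$, and polynomials of degree $\le L+1$ and logarithmic height $O(h)$ whose number is $L^{O(1)}$, the result \cite[Theorem 0.2]{DKS13} gives an identity $\alpha g^\mu=\sum g_aP_a$ on $Y$. Here the $g_a$ have integer coefficients, $\alpha$ is a non-zero integer, and
\[
\mu\ll L^{t+1},\qquad \log|\alpha|\ll L^th+L^{t+1}\log L .
\]
Evaluate at our point and use $|\alpha|_v\geq1/|\alpha|$.
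\end{proof}

\begin{prp}\label{prop:key}
Let $0<\delta<1/(2n)$. There are a number field $k$ and a positive integer $a_0$ such that the following holds for all large $e$, with
\[
L=\lfloor N^{m/n-\delta}\rfloor,\qquad\kappa=N^{a_0},\qquad R=\lfloor\kappa N^{j-2n\delta}\rfloor .
\]
There is a finite family of polynomials $P\in\cO_k[\Xi]$, of degree $\le L$ and with coefficients of house $\le N^{O(\kappa)}$, which satisfy $|P(\Theta)|_v\le p^{-R}$ and do not all vanish at any regular complex matrix.
\end{prp}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Proposition \ref{prop:key}]
Take for $g$ the product of a minor of $\Xi_1$ of size $n$ and a minor of $\Xi_2$ of size $i$, both non-zero at $\Theta$. Lemma \ref{lem:crit} gives $R\ll L^t\kappa\log N$. Hence $j-2n\delta\le tm/n$, and we let $\delta$ tend to $0$.
\end{proof}

\section{Construction of the auxiliary points}\label{sec:points}

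\subsection{The Shimura variety}

Let $\Lambda=\Z^r$ with the diagonal form $(1,\dots,1,-1,-1)$, and let $V=\Lambda\otimes\Q$. The integer $r$ is large, and will be chosen in \S\ref{sec:poly} in terms of $M$, $j$ and $\delta$. Put
\[
\Omega=\{z\in V_\C:\langle z,z\rangle=0,\ \langle z,\bar z\rangle<0\},\qquad
\Gamma=\Spin(V)(\Q)\cap(1+\ell C(\Lambda)).
\]
The group $\Gamma$ is neat, and embeds in $O(\Lambda)$ as a normal subgroup of finite index. Let $B=\Gamma\backslash\Omega$ and $\Sh=B/\C^\times$, so that $\dim B=r-1$. On both, $\Lambda$ defines a variation of Hodge structure of K3 type, with underlying flat bundle $(\cV,\nabla)$. The variety $B$ is the space of non-zero vectors in the line bundle $\omega=F^1\cV$ on $\Sh$. We write $z$ also for the tautological section of $\cV$ on $B$. The map $\nabla z$ identifies the tangent bundle of $B$ with $z^\perp$.

The module $C(\Lambda)$ defines a polarised family of Kuga--Satake varieties with level $\ell$ structure over $\Sh$. This family is defined over $\Qb$, and its classifying map is finite \cite{Del72,MP16}. By \cite{Del82}, $\cV$ is defined over $\Qb$ as a flat subbundle of the endomorphisms of its de Rham homology.

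A point of $\cV^s$ will mean the $\Gamma$-orbit of a pair $(z,\xi)\in\Omega\times V_\C^s$. We set $E=\cV^n$. Right multiplication by an $m\times n$ matrix $\Xi$ is a map $\cV^m\to E$, written $\sigma\mapsto\sigma\Xi$.

\subsection{Hecke translates}

Let $\cF_e$ be the set of isometric embeddings $f:M\to V$ such that $Nf(M_\Z)\subset\Lambda$. To $f$ we attach the point
\[
\sigma_f=\Gamma\cdot\big(f\eta_1,\ (f\eta_1,\dots,f\eta_m)\big)\in\cV^m ,
\]
and we let $\Sigma_e$ be the set of these points. The fibre of our family over $f\eta_1$ is a Kuga--Satake variety for $M$. Lemma \ref{lem:KS} therefore shows that $\sigma_f$ is an algebraic point.

The set $\cT=\{\gamma\in O(V)(\Q):\ell\gamma\Lambda\subset\Lambda\}$ is a finite union of double cosets of $\Gamma$. It defines an algebraic Hecke correspondence on $\Sh$, $B$ and $\cV^s$, compatible with $\nabla$. The argument just given, applied to the fibres of the variation in place of $M$, shows that this correspondence preserves algebraic points. So it is defined over $\Qb$.

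\begin{lmm}\label{lem:hecke}
The set $\Sigma_0$ is finite, and $\Sigma_{e+1}=\cT\Sigma_e$.
\end{lmm}

\begin{proof}
The isometric embeddings form a closed orbit of $O(V)$, so finiteness follows from \cite[Theorem 6.9]{BHC62}. Clearly $\cT\cF_e\subset\cF_{e+1}$.

Conversely, let $f\in\cF_{e+1}$. The lattice $\ell\Lambda+\ell^ef(M_\Z)$ is integral and agrees with $\Lambda$ away from $\ell$. Enlarge it at $\ell$ to a maximal integral lattice $\Lambda'$. Maximal lattices in $V_\ell$ are all isometric, so $\Lambda'$ is unimodular. Being odd and indefinite, it equals $\gamma^{-1}\Lambda$ for some $\gamma\in O(V)(\Q)$. Then $\gamma^{-1}\in\cT$, since $\gamma\in\cT$ and $\gamma^{-1}$ is its adjoint. Moreover $\gamma f\in\cF_e$.
\end{proof}

\begin{lmm}\label{lem:many}
There is an integer $r_1$, depending only on $M_\Z$, with the following property. If $r>r_1$ and $e$ is large, there is a subset $\cF_e'\subset\cF_e$, bounded independently of $e$, with $|\cF_e'|\gg N^{m(r-r_1)}$.
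\end{lmm}

\begin{proof}
For an integral row vector $w$ of length $m$, write $[w]=w^{\mathsf T}w$. The Gram matrix $G$ of $M_\Z$ has exactly two negative eigenvalues, so $G'=G+[u_1]+[u_2]$ is positive definite for suitable $u_1,u_2$. Choose $w_1,\dots,w_s$ such that the $[w_a]$ generate the group of integral symmetric matrices, and $G'$ is a combination of them with strictly positive coefficients. To do so, subtract from $G'$ a small multiple of the sum of a set of generators, and diagonalise the rest over $\Q$. Put $r_1=4s+2$.

Take any $r-r_1$ integral rows $w$ with entries of size at most $\epsilon N$. For $\epsilon$ small and $N$ large, $N^2G'-\sum[w]$ is a combination of the $[w_a]$ with non-negative integer coefficients. Writing each coefficient as a sum of four squares gives $4s$ more rows. Add $Nu_1$ and $Nu_2$ as the last two rows. The resulting matrix has entries $O(N)$, and is that of $Nf$ for some $f\in\cF_e$.
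\end{proof}

From now on $k$ is a number field over which the varieties, bundles and correspondence above, as well as the points of $\Sigma_0$, are defined. We require $k_v$ to contain the entries of $\Theta$, and we allow further enlargements independent of $e$. By Lemma \ref{lem:hecke}, \emph{the set $\Sigma_e$ is stable under $\mathrm{Gal}(\Qb/k)$ and has at most $N^{O(1)}$ elements}.

\subsection{Coordinates and their sizes}\label{ssec:coord}

A power of $\omega$ extends to an ample line bundle on the Baily--Borel compactification \cite{BB66}. Choose a smooth projective normal crossings compactification of $\Sh$ dominating it. The local monodromies of $\cV$ are unipotent, since $\Gamma$ is neat, so $\cV$ has a canonical extension \cite{Del70}, to which the pairing extends.

Using projective integral models at the finite places and continuous metrics at the others, we obtain norms $|\cdot|_w$ on $\omega$ and $\|\cdot\|_w$ on $\cV$ for every place $w$ of $k$. Below, $(c_w)$ denotes a family of constants $\geq1$, almost all equal to $1$. A morphism of bundles on a projective variety has norm at most $c_w$ for some such family. The isomorphisms attached to $\cT$ extend over a compactification of the correspondence, because the extensions of $\omega$ and $\cV$ are functorial. Thus:
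\begin{equation}\label{eq:hecke}\tag{$\star$}
\text{transport along $\cT$ changes both norms by factors in $[c_w^{-1},c_w]$.}
\end{equation}

\begin{lmm}\label{lem:coord}
There are finitely many functions $x_a$, sections $\psi_a$ of $\cV$, and vector fields $\partial_a$ on $B$, all defined over $k$, such that:
\begin{enumerate}
\item the $x_a$ embed $B$ as a locally closed subvariety of affine space, the $\psi_a$ generate $\cV$, and the $\partial_a$ generate the tangent bundle;
\item $\partial_ax_b\in\cO_k[x]$ and $\nabla_{\partial_a}\psi_b\in\sum_c\cO_k[x]\psi_c$;
\item $x_a$, $\psi_a$ and $\nabla_{\partial_a}z$ have norm at most $c_w\max(|z|_w,|z|_w^{-1})^{C}$, for some constant $C$.
\end{enumerate}
\end{lmm}

\begin{proof}
Take for the $x_a$ homogeneous generators of the ring $k[x]$ of modular forms. They satisfy (3) by the Koecher principle. The variety $B$ is open in $\Spec k[x]$, and is covered by finitely many sets $\Spec k[x][1/b]$, where the $b$ are modular forms vanishing on the boundary.

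As $B$ is quasi-affine, $\cV$ is generated by finitely many homogeneous sections. Their products with high powers of the forms $b$ still generate, and have no poles at the boundary. These are the $\psi_a$. Do the same with homogeneous generators of the tangent bundle. For high enough powers we obtain (3), and also (2) with $k$ in place of $\cO_k$. Finally multiply the $\partial_a$ by a suitable integer.
\end{proof}

On $\cV^s$ we use as coordinates the $x_a$ and the fibrewise linear functions $y_{ab}=\langle\psi_a,\xi_b\rangle$. By \eqref{eq:hecke} and Lemmas \ref{lem:hecke} and \ref{lem:coord}, there is an integer $q\geq2$ such that \emph{the coordinates of the points of $\Sigma_e$ have house at most $q^{e+1}$, and become integral when multiplied by $q^{e+1}$}.

We lift the $\partial_a$ horizontally to $E$. For a word $I$ of length $|I|$ in the indices, $\partial_I$ is the corresponding composite. Let $\cP$ be the group of polynomials over $\Z$ in the coordinates of $E$, of degree $\le\kappa$ in $x$ and $\le L$ in $y$. For $F\in\cP$, Lemma \ref{lem:coord}(2) expresses $\partial_IF$ as a polynomial over $\cO_k$, of degree $\le\kappa+O(|I|)$ in $x$ and \emph{still of degree $\le L$ in $y$}. We take $a_0$ so large that
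\[
\kappa\geq|\Sigma_e|\qquad\text{and}\qquad\kappa\geq\binom{L+nr}{nr}.
\]

\section{Compatibility with reduction modulo \texorpdfstring{$p$}{p}}\label{sec:red}

This is the only section in which the special endomorphisms play a role. We show that the points $\sigma\Theta$ lie on few horizontal leaves.

\begin{prp}\label{prop:leaves}
There are $O(N^{nr+7n^2})$ rigid analytic maps $\iota$ from the closed unit polydisc of dimension $r-1$ over $\C_p$ to $E$ such that:
\begin{enumerate}
\item each $\sigma\Theta$ with $\sigma\in\Sigma_e$ equals $\iota(t)$ for some $\iota$ and some $t$ with $|t|_v\le1/p$;
\item the coordinates of $E$ are bounded by $N^{O(1)}$ on the image of $\iota$;
\item there are vector fields $\partial_a^\iota$ on the polydisc, with coefficients bounded by $N^{O(1)}$, such that $(\partial_aF)\circ\iota=\partial^\iota_a(F\circ\iota)$ for all $F$.
\end{enumerate}
\end{prp}

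\begin{proof}
Since $\Sigma_0$ is finite, it suffices to fix $f_*\in\cF_0$ and to treat the points $\sigma_{\gamma f_*}$ with $\gamma\in\cT^e$. We identify $M$ with $f_*(M)\subset V$. Write $\sigma_*=\sigma_{f_*}$ and $\sigma_*\Theta=(z_*,\xi_*)$. Let $A_z$ be the abelian variety over $z\in B$, and $A_*=A_{z_*}$. After enlarging $k$, the variety $A_*$ has good reduction over the integers $\cO_v$ of $k_v$, and all endomorphisms of $\overline A_*$ are defined over the residue field.

\emph{Step 1: the maps.} Choose a small closed polydisc $\cU\subset B$ over $k_v$ centred at $z_*$, and identify it with the unit polydisc. We may assume that our family extends to a formal abelian scheme over it which is constant modulo $p^2$. We may also assume that the Gauss--Manin connection is trivial on $\cU$, with parallel transport given by the crystalline comparison \cite{BO83}. Finally, in this trivialisation of $\cV$, we may assume that $z$ identifies $\cU$ with a neighbourhood of $z_*$ in the isotropic cone.

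The $\ell$-power torsion of the family is constant over $\cU_{\C_p}$. For $\gamma\in\cT^e$, the group $\Gamma\cap\gamma^{-1}\Gamma\gamma$ contains a principal congruence subgroup of $\Spin(V)$ of $\ell$-power level. Hence the Hecke correspondence of $\gamma$ splits over $\cU_{\C_p}$. Its branch through $(z_*,\gamma z_*)$ is an \'etale map $\phi_\gamma:\cU_{\C_p}\to B$, with a horizontal lift to $\cV$ preserving $z$. Put
\[
\iota_\gamma(z)=\phi_\gamma(z,\xi_*),
\]
where $\xi_*$ is extended horizontally. Property (2) follows from \eqref{eq:hecke} and Lemma \ref{lem:coord}(3). Define $\partial_a^{\iota_\gamma}$ as the pull-back of $\partial_a$ by $\phi_\gamma$. Its image under $\nabla z$ is the transport of the section $\nabla_{\partial_a}z$, so it is bounded by $N^{O(1)}$ for the same reasons. Since $\nabla z$ has a bounded left inverse on $\cU$, we get (3).

\emph{Step 2: points on the same leaf.} Let $U=S\oplus M^\perp$, the complement being taken in $V$. This is a positive definite space of special endomorphisms of $\overline A_*$, of dimension $r-n$. The group $\Spin(U)(\Q)$ therefore acts on $\overline A_*$ by quasi-isogenies. It acts by conjugation on $V_\ell$ and on $\cV_{z_*}\otimes k_v$, and it \emph{fixes $\xi_*$}, whose columns are orthogonal to $U$.

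Let $\Delta$ be the subgroup of those $\alpha$ with $\alpha^{\pm1}\in1+p^{c}\End(\overline A_*)[1/\ell]$. For a large fixed $c$, every $\alpha\in\Delta$ has two properties. It lifts to an $\ell$-power quasi-isogeny of $A_*\otimes\cO_v/p^2$. Moreover $\alpha z_*\alpha^{-1}$ is the value of the section $z$ at a point $z_\alpha\in\cU(k_v)$ with $|t|_v\le1/p$.

The Hodge filtration of $A_z$ is the kernel of $z$. So $\alpha$ carries the filtration of $A_*$ to that of $A_{z_\alpha}$. By Grothendieck--Messing theory \cite{Mes72} for the ideal $(p^2)$, it lifts to an $\ell$-power quasi-isogeny $u:A_*\to A_{z_\alpha}$. In particular $A_{z_\alpha}$ and $u$ are defined over $\Qb$. Conjugation by $u$ maps $\cV_{z_*}$ onto $\cV_{z_\alpha}$ and $z_*$ to $z_\alpha$. On Betti realisations it is thus given by an element of $O(\Lambda[1/\ell])$. It transforms $\sigma_*$ into an algebraic point $\sigma_\alpha$, and
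\[
\sigma_\alpha\Theta=(z_\alpha,\xi_*).
\]

For $\gamma\in O(\Lambda[1/\ell])$, the point $\sigma_{\gamma f_*}$ is determined by the lattice $\gamma^{-1}\Lambda_\ell\subset V_\ell$, up to the finite group $O(\Lambda)/\Gamma$. The $\ell$-adic realisation of $u$ is that of $\alpha$. Hence $\phi_\gamma(\sigma_\alpha)$ is a point of this form, with lattice $\alpha^{-1}\gamma^{-1}\Lambda_\ell$, and $\phi_\gamma(\sigma_\alpha)\Theta=\iota_\gamma(z_\alpha)$. It follows that the maps $\iota_{\epsilon\gamma}$, for $\epsilon\in O(\Lambda)/\Gamma$, account for all the points whose lattice is in the $\Delta$-orbit of $\gamma^{-1}\Lambda_\ell$.

\emph{Step 3: counting orbits.} The lattices which occur are self-dual lattices $\Lambda'\subset V_\ell$ containing $NM_\Z$. Such a lattice is determined by $P=\Lambda'\cap U_\ell^\perp$, by $Q=\Lambda'\cap U_\ell$, and by a gluing isomorphism $P^\vee/P\cong Q^\vee/Q$.

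The space $U_\ell^\perp$ has dimension $n$ and lies in $M_\ell$. So $NP_0\subset P\subset N^{-1}P_0^\vee$ for a fixed lattice $P_0$. This leaves $O(N^{2n^2})$ choices for $P$. The group $P^\vee/P$ has $n$ generators and order $O(N^{2n})$, so there are $O(N^{2n^2})$ gluings for given $P$ and $Q$.

Fix a $\Z[1/\ell]$-lattice $U_0\subset U$ on which the pairing has values in $\Z[1/\ell]$. Then $Q\cap U_0$ is an integral positive definite lattice of rank $r'=r-n$ and determinant at most $D=O(N^{2n})$. Its isometry class determines $Q$ up to $O(U_0)$. This group is commensurable with the image of $\Delta$ \cite[Theorem 5.9]{PR94}, so it remains to count isometry classes.

A Minkowski reduced Gram matrix has diagonal $a_1\le\dots\le a_{r'}$ with $\prod a_s\ll D$. There are $O(D^2)$ such diagonals. For each, the number of possibilities for the other entries is
\[
\ll\prod_sa_s^{r'-s}\le\Big(\prod_sa_s\Big)^{(r'-1)/2}.
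\]
There are thus $O(D^{(r'+3)/2})=O(N^{nr+3n})$ classes. Altogether we find $O(N^{nr+7n^2})$ orbits.
\end{proof}

\section{The zero estimate}\label{sec:zero}

In this section we work over $\C$. Put $c_0=(mr_1+d^2)/\delta$. It is essential that $c_0$ does not depend on $r$.

\begin{prp}\label{prop:zero}
Let $\Xi$ be a regular complex matrix. Let $\mathcal Q\subset\cP\otimes\C$ be the space of all $F$ such that
\[
\partial_IF(\sigma\Xi)=0\qquad\text{for all $\sigma\in\Sigma_e$ and $|I|\le(n+1)r\kappa$.}
\]
For $e$ large, and uniformly in $\Xi$, the codimension of $\mathcal Q$ is $\gg\kappa^{r-1}L^{nr-c_0}$.
\end{prp}

\subsection{Points on horizontal subvarieties}

Degrees of subvarieties of $B$ are taken with respect to the embedding $x$.

\begin{lmm}\label{lem:grid}
Fix a compact set $\mathcal K\subset\Omega$. Let $Y\subset B$ be an irreducible closed subvariety of dimension $a$, with preimage $\widehat Y\subset\Omega$. For every non-empty finite set $\mathcal A\subset\C$,
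\[
\sum_{z\in\mathcal A^r\cap\mathcal K}\mult_z\widehat Y\ll\deg Y\cdot|\mathcal A|^a ,
\]
with a constant independent of $Y$ and $\mathcal A$.
\end{lmm}

\begin{proof}
The volume of $\widehat Y$ in a fixed small ball is $O(\deg Y)$, by comparison with the Fubini--Study metric. After covering $\mathcal K$ and rescaling, we may therefore assume that $\widehat Y$ is an analytic set of volume $O(\deg Y)$ in a ball of $\C^r$, whose radius is as large as we like in terms of $r$. The points to be counted then lie in a product of $r$ subsets of the unit disc, each of cardinality $W=|\mathcal A|$.

Let $P_1,\dots,P_r$ be the monic polynomials of degree $W$ with these sets of roots, and put
\[
\varphi=\frac1{2W}\log\sum_s|P_s(z_s)|^2 .
\]
For $|z|\geq2\sqrt r$, the difference $\varphi-\log|z|$ is bounded in terms of $r$. In the region $|z|\geq3\sqrt r$, replace $\varphi$ by $\max(\varphi,2\log|z|-C)$ with $C=C(r)$ large. The new function $\varphi$ is plurisubharmonic, and equals $2\log|z|-C$ outside a ball depending only on $r$.

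By Stokes' theorem and Lelong's formula, $[\widehat Y]\wedge(dd^c\varphi)^a$ has mass $O(\deg Y)$ in a slightly larger ball. Near a point $z'$ of the product set, $\varphi=W^{-1}\log|z-z'|$ up to a bounded function. The mass at $z'$ is thus $W^{-a}\mult_{z'}\widehat Y$, by the comparison theorem for Lelong numbers and Thie's theorem \cite[Ch.~III, \S\S4--7]{Dem}.
\end{proof}

Let $Z\subset E$ be irreducible and closed, and let $Y$ be the closure of its image in $B$. We call $Z$ \emph{horizontal} if it is stable under parallel transport over some smooth dense open subset $Y^\circ\subset Y$. Its fibres over $Y^\circ$ then have the same pure dimension $b$ and the same degree, which we denote by $\deg_{\mathrm f}Z$.

\begin{lmm}\label{lem:count}
If $Z$ is horizontal and $\Xi$ is regular, the number of $f\in\cF'_e$ with $\sigma_f\Xi\in Z$ is
\[
\ll\deg Y\cdot\deg_{\mathrm f}Z\cdot N^{bm/n+d^2},
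\]
with a constant independent of $Z$ and $\Xi$.
\end{lmm}

\begin{proof}
Put $a=\dim Y$. Let $\widetilde Y\to Y$ be a resolution which is an isomorphism over $Y^\circ$. Since $\pi_1(Y^\circ)$ surjects onto $\pi_1(\widetilde Y)$, parallel transport extends $Z|_{Y^\circ}$ to a family $\widetilde Z$ over $\widetilde Y$. By properness its image in $E$ contains $Z$. Over a point $z\in Y$, the fibre $\widetilde Z_{\tilde z}\subset E_z$ depends only on the connected component of the preimage of $z$ containing $\tilde z$. There are at most $\mult_zY$ such components, one for each analytic branch.

\emph{Monodromy.} Suppose that $\sigma_f\Xi\in\widetilde Z_{\tilde z}$, and identify the fibre of the local system at $\tilde z$ with $V$. Let $H$ be the connected algebraic monodromy group of $\widetilde Y$, with Lie algebra $\mathfrak h\subset\mathfrak{so}(V)$. It preserves $\widetilde Z_{\tilde z}$.

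By \cite[4.1.2, 4.2.6]{Del71}, $H$ is reductive, and its invariant tensors form constant sub-variations on a finite cover. So $\mathfrak h$, which is the annihilator of these tensors, is a sub-variation of Hodge structure. For the same reason the derivative of the period map has values in $\mathfrak h^{-1,1}$. The image of $Y$ in $\Sh$ has dimension at least $a-1$, whence $\dim\mathfrak h^{-1,1}\geq a-1$.

Identify $T$ with $f(T)$, and let $T'=T^\perp\subset V$, which is of type $(0,0)$. As Hodge structures,
\[
\mathfrak{so}(V)=\mathfrak{so}(T)\oplus\Hom(T,T')\oplus\mathfrak{so}(T'),
\]
and the two outer terms contribute $d-2$ to $h^{-1,1}$. Since $T$ is simple, the Hodge structure $\mathfrak a=\mathfrak h\cap\Hom(T,T')$ is a sum of $a'$ copies of $T^\vee$, with $a'\geq a-d+1$.

We claim that for every subspace $T_1\subset T_\C$, the restriction map $\mathfrak a_\C\to\Hom(T_1,T'_\C)$ has rank at least $a'\dim T_1$. The algebra of Hodge endomorphisms of $T$ is a commutative field, since it acts faithfully on the line $T^{1,-1}$. Decomposing along its complex embeddings $\tau$ gives $\mathfrak a_\C=\bigoplus_\tau T^\vee_\tau\otimes T'_\tau$, for certain subspaces $T'_\tau\subset T'_\C$ of dimension $a'$. Choose linear forms $\lambda_s\in T^\vee_{\tau_s}$ which restrict to a basis of $T_1^\vee$. Restriction is injective on $\bigoplus_s\lambda_s\otimes T'_{\tau_s}$, and the claim follows.

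Regard $\Xi$ as a map $\C^n\to M_\C$, so that our point is $\xi=f\circ\Xi$. For $u\in\mathfrak a_\C$, the $T'$-component of $u\xi$ is $u\circ\Xi_1$. The claim with $T_1=\mathrm{im}\,\Xi_1$ bounds the dimension of the orbit $H\xi$ from below, and gives
\begin{equation}\label{eq:b1}
b\geq n(a-d+1).
\end{equation}
Next consider the $H$-equivariant map $\pi$ which restricts elements of $\Hom(\C^n,V_\C)$ to $\ker\Xi_2$. Let $b'$ be the dimension of the intersection of $\widetilde Z_{\tilde z}$ with the affine space $\pi^{-1}(\pi\xi)$. Then $b\geq b'+\dim H\pi\xi$. The claim with $T_1=\Xi_1(\ker\Xi_2)$ gives
\begin{equation}\label{eq:b2}
b\geq b'+(n-i)(a-d+1).
\end{equation}

\emph{Counting.} The coordinates of $f\eta_1$, for $f\in\cF_e'$, lie in a set $\mathcal A$ with $O(N^d)$ elements. By \S\ref{ssec:matrix}, $f\eta_1$ determines $f|_T$. Lemma \ref{lem:grid} shows that there are $O(\deg Y\cdot N^{da})$ possibilities for the pair $(f|_T,\widetilde Z_{\tilde z})$.

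Fix such a pair. Then $\pi\xi$ is fixed. Since $\Xi_2$ is surjective, $f|_{M_0}\mapsto f\circ\Xi$ is an affine isomorphism from $\Hom(M_0,V_\C)$ onto $\pi^{-1}(\pi\xi)$. So $f|_{M_0}$ lies on an algebraic set of dimension $b'$ whose components have total degree at most $\deg_{\mathrm f}Z$. It also lies in a product of sets of cardinality $O(N)$. By induction on the dimension, cutting with coordinate hyperplanes, this leaves $O(\deg_{\mathrm f}Z\cdot N^{b'})$ possibilities.

Finally $d-n+i=j$. Using \eqref{eq:b2} and then \eqref{eq:b1},
\[
da+b'\le b+ja+(n-i)(d-1)\le bm/n+d(d-1).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:zero}}

Let $Z_s\subset E$ be the zero scheme of the $\partial_IF$ with $F\in\mathcal Q$ and $|I|\le s$. Call $Z$ \emph{persistent} if it is an irreducible component of both $Z_{s\kappa}$ and $Z_{(s+1)\kappa}$ for some $0\le s<(n+1)r$. The local dimension of $Z_{s\kappa}$ at a point $\sigma\Xi$ is non-increasing in $s$, and $\dim E=(n+1)r-1$. So every $\sigma\Xi$ lies on a persistent $Z$. We keep the notation $Y$, $a=\dim Y$ and $b=\dim Z-a$.

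\emph{Persistent varieties are horizontal.} Let $\mathcal E$ be the flat bundle on $B$ of fibrewise polynomial functions of degree $\le L$ on $E$. Its rank is $\binom{L+nr}{nr}\le\kappa$. Over a smooth dense open $Y^\circ\subset Y$, the $\partial_IF$ with $|I|\le s'$ generate a subbundle $\mathcal G_{s'}\subset\mathcal E|_{Y^\circ}$ for each $s'\le(s+1)\kappa+1$. By considering ranks, $\mathcal G_{s'}=\mathcal G_{s'+1}$ for some $s'$ between $s\kappa$ and $(s+1)\kappa$. Then $\mathcal G_{s'}$ is stable under $\nabla$. Its zero set $Z_{s'}|_{Y^\circ}$ is therefore stable under parallel transport, and so is the irreducible component $Z|_{Y^\circ}$.

\emph{Their degrees.} Let $c=r-1-a$. Near a general point of $Z$, trivialise $E$ horizontally and choose coordinates $t$ on $B$ with $Y=\{t_1=\dots=t_c=0\}$. Locally $Z$ is the product of $Y$ with a fibre, whose ideal we call $\mathfrak b$. The equations of $Z_{s\kappa}$ vanish on $Z$ together with their $t$-derivatives of order $\le\kappa$. They thus lie in $(t_1,\dots,t_c)^{\kappa+1}+\mathfrak b$. Hence $Z_{s\kappa}$ has length at least $\binom{\kappa+c}{c}\gg\kappa^c$ along $Z$.

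Let $E^*$ be the closure of $E$ in the product of the two projective spaces with affine coordinates $x$ and $y$, and let $H_1,H_2$ be the hyperplane classes. The equations of $Z_{s\kappa}$ are sections of $C\kappa H_1+LH_2$, for a constant $C$. The closure of $Z$ has intersection number $\deg Y\cdot\deg_{\mathrm f}Z$ with $H_1^aH_2^b$. B\'ezout's inequality for the components of a given codimension, counted with their lengths (\cite[\S12.2]{Ful}; compare \cite[Proposition 3.3]{Phi86b}), gives
\[
\kappa^c\sum_Z\deg Y\cdot\deg_{\mathrm f}Z\ll E^*\cdot(C\kappa H_1+LH_2)^{c+nr-b}H_1^aH_2^b\ll\kappa^cL^{nr-b}.
\]
The sum is over the persistent $Z$ with given $s$, $a$ and $b$. The last step uses $E^*\cdot H_1^r=0$ and $L\le\kappa$.

\emph{One of them has large fibres.} There are boundedly many triples $(s,a,b)$. By Lemmas \ref{lem:many} and \ref{lem:count}, some persistent $Z$ satisfies
\[
N^{m(r-r_1)}\ll L^{nr-b}N^{bm/n+d^2}\le N^{mr+d^2-\delta(nr-b)}.
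\]
For $e$ large this forces $b\geq nr-c_0$.

\emph{Conclusion.} For this $Z$, take $z\in Y^\circ$, with maximal ideal $\mathfrak m\subset\cO_{B,z}$. By Lemma \ref{lem:coord}(1), $\cP\otimes\C$ surjects onto $\mathcal E/\mathfrak m^{\kappa+1}\mathcal E$. The connection identifies this space with $(\cO_{B,z}/\mathfrak m^{\kappa+1})\otimes\mathcal E_z$. Now restrict the polynomials in $\mathcal E_z$ to the fibre of $Z$ over $z$, which has dimension $b$. The image has dimension at least
\[
\binom{\kappa+r-1}{r-1}\binom{L+b}{b}\gg\kappa^{r-1}L^{nr-c_0}.
\]
Since $Z\subset Z_\kappa$, the space $\mathcal Q$ lies in the kernel. \qed

\section{Construction of the small polynomials}\label{sec:poly}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Choose $r>r_1$ such that
\begin{equation}\label{eq:r}
n\delta r>mc_0+7n^2 .
\end{equation}
Let $F\in\cP$, let $|I|\le(n+1)r\kappa$, and let $\beta$ be a monomial of degree $<|\Sigma_e|$ in the coordinates of $\cV^m$. For a large fixed integer $C$, set
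\[
P_{F,I,\beta}(\Xi)=q^{C(e+1)\kappa}\sum_{\sigma\in\Sigma_e}\beta(\sigma)\,\partial_IF(\sigma\Xi).
\]
This polynomial has degree $\le L$. Its coefficients lie in $k$, because $\Sigma_e$ is Galois stable, and they are integral by \S\ref{ssec:coord}. If the coefficients of $F$ have size at most $2^\kappa$, those of $\partial_IF$ have house at most $\kappa^{O(\kappa)}$, and those of $P_{F,I,\beta}$ have house at most $N^{O(\kappa)}$.

Consider the matrix $\mathbf M$ of the linear map $F\mapsto(P_{F,I,\beta}(\Theta))_{I,\beta}$, in the basis of monomials. Its entries lie in $\cO_v$. For each $\iota$ of Proposition \ref{prop:leaves}, the function $F\circ\iota$ is bounded by $N^{O(\kappa)}$. Split it into its Taylor polynomial of degree $<2R$ and a remainder. On $|t|_v\le1/p$ the remainder is bounded by $N^{O(\kappa)}p^{-2R}$. Each $\partial_a^\iota$ has operator norm at most $N^{O(1)}$ there. The total contribution of the remainders to $P_{F,I,\beta}(\Theta)$ is therefore at most $N^{O(\kappa)}p^{-2R}$, which is $\le p^{-R}$ for $e$ large.

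Thus $\mathbf M$ is within $p^{-R}$ of a matrix over $\C_p$ of rank at most
\[
J\ll N^{nr+7n^2}R^{r-1},
\]
the number of Taylor coefficients retained. Elementary divisors are unchanged by extension of scalars, so all but at most $J$ of those of $\mathbf M$ are divisible by $p^R$. It follows that $\mathbf MF$ takes at most $p^{[k_v:\Q_p]JR}$ values modulo $p^R$.

Let $\cP_0$ be the set of $F\in\cP$ with coefficients of size at most $2^\kappa$ and $\mathbf MF\equiv0\bmod p^R$. Choose $\mu$ monomials forming a basis of a complement to its span. The $2^{\kappa\mu}$ combinations of these monomials with coefficients in $\{0,\dots,2^\kappa-1\}$ have distinct images modulo $p^R$. Hence
\begin{equation}\label{eq:mu}
\mu\ll JR/\kappa\ll\kappa^{r-1}N^{mr-2n\delta r+7n^2}.
\end{equation}

The required family consists of the $P_{F,I,\beta}$ with $F\in\cP_0$. It only remains to exclude a regular common zero $\Xi$. The monomials $\beta$ span all functions on $\Sigma_e$. At such a zero we would therefore have $\cP_0\subset\mathcal Q$, and Proposition \ref{prop:zero} would give
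\[
\mu\gg\kappa^{r-1}L^{nr-c_0}\gg\kappa^{r-1}N^{mr-n\delta r-mc_0}.
\]
For large $e$ this contradicts \eqref{eq:r} and \eqref{eq:mu}.
\end{proof}

\section{The case of K3 surfaces}

We first pass from subspaces to individual classes.

\begin{crl}\label{cor:classes}
Let $T$ be admissible of rank $d$, without non-zero Hodge classes. Let $s_1,\dots,s_j\in\SE(T)$ be linearly independent. Their coordinates in a basis of $T_{\dR}$ generate a field of transcendence degree at least $jd/(j+d)$.
\end{crl}

\begin{proof}
Let $M=T\oplus\Q^j$, where $\Q^j$ is of type $(0,0)$ with orthonormal basis $h_1,\dots,h_j$. A Kuga--Satake variety for $M$ is also one for $T$. By Lemma \ref{lem:KS}, $M$ is admissible and $\SE(T)\subset\SE(M)$. The span $S$ of the $s_a+h_a$ satisfies the hypotheses of Theorem \ref{thm:main}, with $m=d+j$. The subspace $S\otimes\Qb_p$ is defined over the field generated over $\Qb$ by the coordinates of the $s_a$.
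\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K3}]
Choose the embeddings so that they induce the given place of $K$. The degree of a polarised K3 surface is even, so $p$ is odd. Give the primitive part $M$ of $H^2(X(\C),\Q(1))$ the negative of the intersection form.

We use the Kuga--Satake construction in mixed characteristic, due in this generality to Madapusi Pera \cite[\S5]{MP15}. It shows that $M$ is admissible, and that $M_{\dR}$ is the primitive de Rham cohomology of $X_{\Qb}$. It also identifies the primitive classes in $\NS(\overline X)\otimes\Q$ with special endomorphisms, compatibly with the $\ell$-adic and crystalline realisations.

Let $T\subset M$ be the transcendental part, of rank $d$. Let $S$ be the orthogonal complement of $\NS(X_{\Qb})$ in $\NS(\overline X)\otimes\Q$. Then $S\subset\SE(T)$ has dimension $j$, and Corollary \ref{cor:classes} gives the bound in (1). The Tate conjecture holds for $\overline X$ \cite{MP15}, so $j=d$ in the supersingular case.

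Let $\Phi$ be the linearised Frobenius and $q_v$ the order of the residue field. By the Tate conjecture again, $S\otimes\Qb_p$ is the kernel of $\Phi^s-q_v^s$ on $T_{\dR}\otimes\Qb_p$, for $s$ sufficiently divisible. It is thus defined over the field generated over $\Qb$ by the entries of $\Phi$. Part (2) follows from Theorem \ref{thm:main} applied to $T$.
\end{proof}

Van Luijk's quartics of geometric Picard number one \cite{vL07} are defined by a congruence modulo $6$. For $p\geq7$ with $p\equiv3\bmod4$, we can ask in addition that they reduce modulo $p$ to the Fermat quartic, which is supersingular. Each such surface has at least eleven algebraically independent crystalline periods at $p$.

\begin{rmk}\label{rmk:sharp}
Suppose that $\overline X$ is supersingular and that $T$ has complex multiplication by a field $F$ of degree $d$. The elements of $F$ of relative norm one are Hodge isometries of $T$. They induce quasi-isogenies of the Kuga--Satake variety attached to $C(T)$, so they preserve $S=\SE(T)$. The comparison map $S\otimes\Qb_p\to T_{\dR}\otimes\Qb_p$ is then an $F$-linear isometry. Such isometries form a torsor over $\Qb$ under a torus of dimension $d/2$. So equality holds in Theorem \ref{thm:K3}(1).
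\end{rmk}

\begin{crl}\label{cor:ab}
Let $A$ be an abelian surface over $\Qb$ with $\End(A)=\Z$ and good supersingular reduction at $v$. The entries of the matrices of the endomorphisms of $\overline A$, in a basis of $H^1_{\dR}(A/\Qb)$, generate a field of transcendence degree at least $3$.
\end{crl}

\begin{proof}
Fix a polarisation, and let $T$ be the space of self-adjoint endomorphisms of $H_1(A,\Q)$ of trace zero. The square of each is a scalar. This makes $T$ a Hodge structure of K3 type of rank $5$, without non-zero Hodge classes, for which $A$ is a Kuga--Satake variety. The space $\SE(T)$ consists of the symmetric elements of trace zero in $\End(\overline A)\otimes\Q$. It has dimension $5$, since $\overline A$ has Picard number $6$. Corollary \ref{cor:classes} gives the bound $5/2$, and hence $3$.
\end{proof}

\end{document}
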